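# Irreducibility of unitary representations of rank one Lie groups restricted to discrete subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple Lie group of real rank one. Cowling and Steger proved that every irreducible unitary representation of $G$ outside the discrete series remains irreducible on a lattice. We find all discrete subgroups with this property: they are the groups whose geodesic flow is ergodic. For an arbitrary Zariski dense discrete subgroup we construct irreducible components of non-tempered representations by restricting vectors to the conical limit set. This gives a sharp irreducibility threshold for normal subgroups of lattices, and a rigidity theorem of Bishop–Steger type in infinite covolume.

## 1. Introduction

Two classical theorems describe the restriction of a unitary representation of a simple Lie group $G$ to a lattice. Cowling and Steger [CS] proved that an irreducible representation outside the discrete series stays irreducible. Bishop and Steger [BS] proved, for $PSL(2,\mathbb R)$, that the restricted representation determines the embedding of the lattice. These theorems leave open what happens in infinite covolume, and in particular whether the conclusion of [CS] characterizes lattices.

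Irreducibility has since been proved for boundary representations of cocompact, convex cocompact and hyperbolic groups [BM, Bo, Ga], and for analogues of the complementary series of such groups [Bc, BP]. Those representations are built on the boundary of the discrete group. We know of no discrete subgroup of infinite covolume for which the conclusion of [CS] has been established.

Our starting point is a method for reductive subgroups. Zhang [Z] realizes a complementary series $\pi_\nu$ of a rank one group on the boundary sphere. He shows that restriction of functions to the boundary of a symmetric subgroup $H$ is bounded for small $\nu$, and so obtains a discrete component under $H$. See [SV, NO] for earlier uses of such boundary values.

Here we replace the subsphere by the conical limit set $\Lambda_c$ of a discrete group $\Gamma$. The bound $\nu<\rho_H$ becomes $\nu<\delta/2$, where $\delta$ is the critical exponent. There is no longer a compact group with which to decompose the restriction map, so we estimate it by the energy of measures on $\Lambda_c$.

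The results are collected in the following theorem; see Theorems 3.6, 3.10, 4.4 and Corollary 3.8. The exponent $\nu$ of a non-tempered representation is the rate of decay of its matrix coefficients (§2.3).

**Theorem 1.1.** *Let $G$ be a connected simple Lie group of real rank one with trivial center, and let $\Gamma\subset G$ be discrete.*

1. *Every irreducible unitary representation of $G$ outside the discrete series is irreducible on $\Gamma$ if and only if the geodesic flow on $\Gamma\backslash G/M$ is ergodic.*
2. *Let $\Gamma$ be Zariski dense, and let $\pi$ be infinite-dimensional, irreducible, unitary and non-tempered, with exponent $\nu$. If $\nu<\delta/2$, restriction to $\Lambda_c$ defines an irreducible component of $\pi|_\Gamma$ of multiplicity one. If $\nu>\delta/2$, then $\pi|_\Gamma$ has no irreducible subrepresentation.*
3. *If $\Gamma$ is an infinite normal subgroup of a lattice, such a $\pi$ is irreducible on $\Gamma$ if and only if $\nu<\delta/2$.*
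4. *If $\Gamma$ is Zariski dense and $\pi_\nu$ is a spherical complementary series with $\nu<\delta/2$, then $\pi_\nu|_\Gamma$ determines $G$, $\nu$ and the discrete Zariski dense embedding of $\Gamma$, up to isomorphism.*

Thus the conclusion of [CS] does not characterize lattices. It holds for a $\mathbb Z^d$-cover of a compact real hyperbolic manifold exactly when $d\le2$, by [Re]. It holds for a finitely generated Kleinian group in $PSL(2,\mathbb C)$ exactly when the limit set is the whole sphere, by [Ca] and the tameness theorem [A, CG]. In $Sp(n,1)$, $n\ge2$, and in $F_{4(-20)}$ it holds only for lattices, by [CI].

The threshold has a heuristic explanation. Vectors of $\pi$ have $\rho-\nu$ derivatives on a sphere of homogeneous dimension $2\rho$. They should have a trace on a set of dimension $\delta$ when $\rho-\nu$ exceeds half the codimension, that is, when $\nu<\delta/2$.

Several further ideas are borrowed. Averaging over the group to obtain a rank one operator follows [BM]. The semigroups of §3.3 follow [BJ], and Lemma 3.1 adapts an argument of [CHH]. The relation between $\delta$ and decay of coefficients appears in [Sh].

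## 2. Preliminaries

### 2.1. Rank one groups

Write $G=KAN$ and $P=MAN$, and let $\bar N$ be opposite to $N$. The group $M$ is connected. As in [Z], put $a_t=\exp(tH_0)$, where the indivisible positive root equals $1$ on $H_0$, and regard the half sum $\rho$ of positive roots as a number.

Give $X=G/K$ the metric for which $a_to$ has unit speed, where $o=eK$. Its curvature is at most $-1$. Its boundary is $S=K/M=G/P$, and $P$ fixes $\xi_+$, where $\xi_\pm=\lim_{t\to\infty}a_{\pm t}o$. Put $|g|=d(o,go)$ and fix decompositions $g=k(g)a_{|g|}k'(g)$.

The Gromov product is $(x|y)=\frac12\big(d(o,x)+d(o,y)-d(x,y)\big)$, and inside it we write $g$ for $go$. It extends continuously to $\bar X=X\cup S$ and is infinite only on the diagonal of $S$. It does not decrease when either point moves outward along its ray from $o$. For a constant $\kappa$ we have
$$|gh|=|g|+|h|-2(g^{-1}|h),\qquad (gx|y)\le(g|y)+(x|g^{-1}y),\tag{2.1}$$
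$$(x|z)\ge\min\{(x|y),(y|z)\}-\kappa.\tag{2.2}$$
The angle at $o$ between $\xi,\eta\in S$ is $O(e^{-(\xi|\eta)})$. The set $\{\eta:(\xi|\eta)\ge t\}$ has area $O(e^{-2\rho t})$.

### 2.2. Discrete subgroups

The critical exponent $\delta\le2\rho$ is the abscissa of convergence of $\sum_\Gamma e^{-s|\gamma|}$. A point $\xi\in S$ belongs to $\Lambda_c$ if, for some $D$, the ray $[o,\xi)$ passes within distance $D$ of infinitely many points $\gamma o$. A non-elementary $\Gamma$ fixes no point of $S$.

By the Hopf–Tsuji–Sullivan theorem [Su, R1], the following are equivalent:

- $\sum_\Gamma e^{-2\rho|\gamma|}=\infty$;
- $\Lambda_c$ has full measure in $S$;
- the flow $g\mapsto ga_t$ on $\Gamma\backslash G$ is conservative;
- the geodesic flow on $\Gamma\backslash G/M$ is ergodic.

We then call $\Gamma$ *recurrent*. Lattices are recurrent. A recurrent group has $\delta=2\rho$ and limit set $S$, and is therefore Zariski dense.

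We also use two standard facts [D, §§13.8, 14.1]. A vector $u$ with $\langle\pi(\gamma)u,u\rangle\in\ell^2(\Gamma)$ generates a subrepresentation of the regular representation. The regular representation of an infinite discrete group has no irreducible subrepresentation.

### 2.3. Representations

Every irreducible tempered representation outside the discrete series is a summand of a unitary principal series [Kn]. For the other representations we use the following form of the Langlands classification. See [Kn, Lemma 7.23 and Chapters VIII, XVI], and [W, Chapter 11] for the passage to smooth vectors.

**Lemma 2.1.** *Let $(\pi,\mathcal H)$ be infinite-dimensional, irreducible, unitary and non-tempered. There are $\nu\in(0,\rho)$, an irreducible unitary representation $(\sigma,V)$ of $M$, continuous surjective $M$-maps $\ell_\pm:\mathcal H^\infty\to V$, and a continuous seminorm $q$ on $\mathcal H^\infty$ such that*
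$$|\langle\pi(g)u,v\rangle|\le e^{-\nu|g|}q(u)q(v),\qquad \lim_{t\to\infty}e^{\nu t}\langle\pi(a_t)u,v\rangle=\langle\ell_-u,\ell_+v\rangle.\tag{2.3}$$

By equicontinuity the limit is uniform on compact subsets of $\mathcal H^\infty$. Put $Rv(g)=\ell_+(\pi(g)^{-1}v)$. Then (2.3) gives
$$Rv(gma_tn)=e^{-\nu t}\sigma(m)^{-1}Rv(g),$$
so $R$ realizes smooth vectors as sections of the bundle $K\times_MV$ over $S$. For the spherical complementary series $\pi_\nu$ this is the realization of [Z], with the same parameter. In that case $V=\mathbb C$, and the spherical function is bounded above and below by positive multiples of $e^{-\nu|g|}$.

For $h=\bar nma_rn$ in the open cell $\Omega=\bar NMAN$, put $\Phi(h)=e^{-\nu r}\sigma(m)$. We have
$$a_sha_t=(a_s\bar na_{-s})\,ma_{s+r+t}\,(a_{-t}na_t),$$
and the outer factors tend to the identity. Hence
$$\lim_{s,t\to\infty}e^{\nu(s+t)}\langle\pi(a_sha_t)u,v\rangle=\langle\Phi(h)\ell_-u,\ell_+v\rangle,\tag{2.4}$$
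uniformly for $h$, $u$, $v$ in compact subsets of $\Omega$ and $\mathcal H^\infty$.

## 3. Restriction of non-tempered representations

In this section $\pi$ is as in Lemma 2.1 and $\Gamma$ is non-elementary.

### 3.1. A criterion of boundedness

For a finitely supported function $\omega$ on $G$, put $\check\omega(g)=\omega(g^{-1})$ and
$$p(\omega)=\sup_{h\in G}e^{\nu|h|}\sum_g|\omega(g)|e^{-\nu|hg|}=\sup_{x\in X}\sum_g|\omega(g)|e^{-\nu|g|+2\nu(g|x)}.$$

**Lemma 3.1.** *We have $p(\omega*\omega')\le p(\omega)p(\omega')$ and $\|\pi(\omega)\|^2\le p(\omega)p(\check\omega)$.*

*Proof.* The first inequality follows by summing over the second factor first. With (2.3) it gives, for smooth $u$ and every $j$,
$$\langle(\pi(\omega)^*\pi(\omega))^ju,u\rangle\le q(u)^2\big(p(\omega)p(\check\omega)\big)^j.$$
So the spectral measure of $\pi(\omega)^*\pi(\omega)$ at $u$ is supported in $[0,p(\omega)p(\check\omega)]$. Smooth vectors are dense. ∎

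### 3.2. Restriction to subsets of the sphere

The energy of a finite positive measure $\mu$ on $S$ is
$$I(\mu)=\iint e^{2\nu(\xi|\eta)}\,d\mu(\xi)\,d\mu(\eta).$$

**Lemma 3.2.** *Let $I(\mu)<\infty$ and let $f$ be a continuous section of $K\times_MV$. There is a unique vector $R^*(f\mu)\in\mathcal H$ such that*
$$\langle R^*(f\mu),v\rangle=\int_S\langle f,Rv\rangle\,d\mu\qquad(v\in\mathcal H^\infty).$$
*It satisfies $\|R^*(f\mu)\|^2\le C\|f\|_\infty^2I(\mu)$.*

*Proof.* Choose a linear right inverse $j$ of $\ell_-$ and a Borel section $\xi\mapsto k_\xi$ of $K\to S$. Put
$$U_t=e^{\nu t}\int\pi(k_\xi a_t)\,jf(k_\xi)\,d\mu(\xi).$$
The estimate in (2.3) gives
$$\|U_t\|^2\le C\|f\|_\infty^2\iint e^{2\nu(k_\xi a_t|k_\eta a_t)}\,d\mu\,d\mu\le C\|f\|_\infty^2I(\mu).$$
The limit in (2.3) gives $\langle U_t,v\rangle\to\int\langle f,Rv\rangle\,d\mu$. So $U_t$ converges weakly to the required vector. ∎

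For a Borel set $Y\subset S$, let $\mathcal H(Y)$ be the closed span of the vectors $R^*(f\mu)$ with $\mu$ concentrated on $Y$. Its orthogonal complement is the kernel of restriction to $Y$. We record two consequences of the lemma.

- If $\mu_n\to\mu$ weakly with bounded energies, then $R^*(f\mu_n)\to R^*(f\mu)$ weakly.
- We have $\pi(g)R^*(f\mu)=R^*(f^g\,g_*\mu)$, where $f\mapsto f^g$ is a bijection of the continuous sections. In particular $\pi(g)\mathcal H(Y)=\mathcal H(gY)$.

### 3.3. Measures on the limit set

**Lemma 3.3.** *Suppose $2\nu<\delta$. There are $L>0$ and a finite set $\Sigma\subset\Gamma$, with $\#\Sigma>e^{2\nu L}$ and $|g|\le L$ on $\Sigma$, having the following properties. Let $\gamma_n=g_1\cdots g_n$, with independent letters uniform in $\Sigma$.*

1. *Distinct words of length $n$ give distinct elements, and $|\gamma_n|\ge n$.*
2. *The points $\gamma_no$ converge to a point of $\Lambda_c$, whose law we denote by $\mu_+$. The law of $(\gamma_no,\gamma_n^{-1}o)$ converges to a product $\mu_+\otimes\mu_-$.*
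3. *There is $C_0$ such that, for all $n$ and all $x\in\bar X$,*
$$\mathbb E\,e^{2\nu(\gamma_n^{\pm1}|x)}\le C_0,\qquad\int e^{2\nu(\xi|x)}\,d\mu_+(\xi)\le C_0.$$

*Proof.* Fix $s$ with $2\nu<s<\delta$. By compactness and discreteness there is $(\xi,\eta)\in S\times S$ such that, for every neighborhood $U\times U'$ of it in $\bar X\times\bar X$, the sum of $e^{-s|\gamma|}$ over $(\gamma o,\gamma^{-1}o)\in U\times U'$ diverges. Multiplying on the left by $b\in\Gamma$ replaces $(\xi,\eta)$ by $(b\xi,\eta)$, so we may assume $\xi\ne\eta$. Choose $U,U'$ with disjoint closures. The Gromov product is then at most some $D$ on $U\times U'$.

For arbitrarily large $L$, at least $e^{sL}/L^2$ of these elements satisfy $L-1<|\gamma|\le L$. Select a subset $\Sigma$ in which both $d(go,ho)$ and $d(g^{-1}o,h^{-1}o)$ exceed $2D+6\kappa+3$ for $g\ne h$. This costs a factor independent of $L$. So for a suitable $L>2D+3\kappa+2$ we have $\#\Sigma>e^{2\nu L}$. The conditions are symmetric under $\Sigma\mapsto\Sigma^{-1}$.

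We claim that, for $g\in\Sigma$ and every word $\beta$,
$$(g^{-1}|\beta)\le D+\kappa,\qquad\text{and hence}\qquad(g|g\beta)\ge L-1-D-\kappa.\tag{3.1}$$
This is clear for the empty word. If $\beta=h\beta'$, induction gives $(h|\beta)>D+\kappa$. Since $(g^{-1}|h)\le D$, the claim follows from (2.2). It implies $|g\beta|\ge|\beta|+1$.

Let $\alpha$ be a word with last letter $g$. By (3.1) for $\Sigma^{-1}$ we have $(g^{-1}|\alpha^{-1})>D+2\kappa$. Hence (2.2) and (3.1) give $(\alpha^{-1}|\beta)\le D+2\kappa$, that is,
$$(\alpha|\alpha\beta)\ge|\alpha|-D-2\kappa.$$
So the prefixes of an infinite word converge to a boundary point and stay within bounded distance of its ray. Up to an error tending to zero, the direction of $\gamma_no$ depends only on the first half of the word, and that of $\gamma_n^{-1}o$ only on the second half. This proves (2).

For distinct letters $g,h$ we have $(g|h)\le L-D-3\kappa-\frac32$. Two applications of (2.2), together with (3.1), give
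$$(g\beta|h\beta')\le(g|h)+2\kappa<L-1-D-\kappa\le|g\beta|.$$
Thus $g\beta\neq h\beta'$, which completes (1). Also, if two words $\gamma,\gamma'$ of length $n$ have longest common prefix of length $j$, then $(\gamma|\gamma')\le(j+1)L$.

Given $x$, choose a word $\gamma'$ of length $n$ maximizing $(\gamma'|x)$. Then $(\gamma|x)\le(\gamma|\gamma')+\kappa$ for every word $\gamma$ of length $n$. Therefore
$$\mathbb E\,e^{2\nu(\gamma_n|x)}\le e^{2\nu\kappa}\sum_{j\ge0}(\#\Sigma)^{-j}e^{2\nu(j+1)L}=:C_0<\infty.$$
The same bound holds for $\gamma_n^{-1}$, and Fatou's lemma gives it for $\mu_+$. ∎

In particular $\mu_+$ has finite energy and no atoms. Put $\omega_n(\gamma)=\mathbb P(\gamma_n=\gamma)e^{\nu|\gamma|}$. Then
$$p(\omega_n)\le C_0,\qquad p(\check\omega_n)\le C_0.\tag{3.2}$$

### 3.4. Discrete components

In Lemma 3.4 and Proposition 3.5 we assume that $\Gamma$ is Zariski dense or that $\pi$ is spherical.

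**Lemma 3.4.** *There are finitely many $b\in\Gamma$ and continuous maps $c_b:K\times K\to(\operatorname{End}V)^*$, with compact support in $\{(k',k):k'bk\in\Omega\}$, such that*
$$\sum_bc_b(k',k)(B)\,\Phi(k'bk)=B\qquad(B\in\operatorname{End}V).$$

*Proof.* By compactness and a partition of unity, it suffices to show that for fixed $k',k$ the operators $\Phi(h)$, $h\in k'\Gamma k\cap\Omega$, span $\operatorname{End}V$.

If $V=\mathbb C$, we need only one such $h$. It exists because $\Omega=\{h:h\xi_+\ne\xi_-\}$ and $\Gamma$ fixes no boundary point.

Otherwise let $\varphi$ be a nonzero linear form on $\operatorname{End}V$. By Burnside's theorem, $\varphi\circ\sigma$ is a nonzero polynomial function on the connected group $M$. Hence
$$(G\setminus\Omega)\cup\{\bar nma_rn:\varphi(\sigma(m))=0\}$$
is semialgebraic with empty interior. It is not Zariski dense, so it does not contain $k'\Gamma k$. ∎

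**Proposition 3.5.** *Suppose $2\nu<\delta$. There is $y\in\mathcal H\setminus\{0\}$ such that, for every continuous section $f$, the operator*
$$\Theta_f:u\mapsto\langle u,y\rangle R^*(f\mu_+)$$
*belongs to the von Neumann algebra $\pi(\Gamma)''$.*

*Proof.* Let $\alpha,\beta$ be independent copies of $\gamma_n$. Pass to a subsequence along which the law of $k'(\beta)$ converges to a measure $m$ on $K$. Choose a smooth $u_0$ such that $\ell_-\pi(k')u_0\ne0$ at some point $k'$ of the support of $m$. Define $B\in\operatorname{End}V$ by
$$Bz=\langle z,\ell_-\pi(k'(\beta))u_0\rangle\,f(k(\alpha)),$$
and put
$$\Theta_n=\mathbb E\sum_bc_b\big(k'(\alpha),k(\beta)\big)(B)\;e^{\nu|\alpha|+\nu|\beta|}\,\pi(\alpha b\beta).$$
The coefficients of $\Theta_n$ are dominated by $C\sum_b\omega_n*\delta_b*\omega_n$. By Lemma 3.1 and (3.2), the norms $\|\Theta_n\|$ are bounded.

For smooth $u,v$, formula (2.4) and Lemma 3.4 give
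$$\langle\Theta_nu,v\rangle=\mathbb E\big\langle B\,\ell_-\pi(k'(\beta))u,\,Rv(k(\alpha))\big\rangle+o(1).$$
By independence this converges to
$$\int_K\langle\ell_-\pi(k')u,\ell_-\pi(k')u_0\rangle\,dm(k')\;\cdot\;\langle R^*(f\mu_+),v\rangle.$$
The first factor is independent of $f$ and positive at $u=u_0$. The second is nonzero when $f=Rv$ and $Rv$ does not vanish on the support of $\mu_+$. Hence the first factor is a bounded nonzero functional $\langle u,y\rangle$, and $\Theta_n\to\Theta_f$ weakly. ∎

**Theorem 3.6.** *Let $\Gamma$ be non-elementary, and assume that $\Gamma$ is Zariski dense or $\pi$ is spherical.*

1. *If $2\nu<\delta$, then $\mathcal H(\Lambda_c)$ is a nonzero irreducible subrepresentation of $\pi|_\Gamma$ of multiplicity one. In particular $\pi|_\Gamma$ is irreducible if and only if $\mathcal H(\Lambda_c)=\mathcal H$.*
2. *If $\sum_\Gamma e^{-2\nu|\gamma|}<\infty$, in particular if $2\nu>\delta$, then $\pi|_\Gamma$ is contained in a multiple of the regular representation. It has no irreducible subrepresentation.*

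*Proof.* Part (2) follows from (2.3) and §2.2.

For (1), let $\mathcal H_0$ be the closed span of the vectors $R^*(f\,\gamma_*\mu_+)$, $\gamma\in\Gamma$. It is nonzero, invariant and contained in $\mathcal H(\Lambda_c)$. If $T$ commutes with $\pi(\Gamma)$, it commutes with each $\Theta_f$. Therefore
$$TR^*(f\mu_+)=c\,R^*(f\mu_+),\qquad c=\langle Ty,y\rangle/\|y\|^2,$$
and so $T=c$ on $\mathcal H_0$. This says that $\mathcal H_0$ is irreducible and has multiplicity one.

It remains to show that $R^*(f\mu)\in\mathcal H_0$ for every $\mu$ of finite energy on $\Lambda_c$. By an increasing approximation, we may assume that $\mu$ is concentrated on the conical points with a fixed constant $D$. Enumerate $\Gamma$. Let $b_n(\xi)$ be the first element with $|b_n(\xi)|\ge n$ such that $b_n(\xi)o$ is within distance $D$ of $[o,\xi)$. Put
$$\mu_n=\int b_n(\xi)_*\mu_+\,d\mu(\xi).$$

Applying (2.1) and Lemma 3.3(3) in each variable gives
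$$\iint e^{2\nu(b\zeta|b'\zeta')}\,d\mu_+(\zeta)\,d\mu_+(\zeta')\le C_0^2\,e^{2\nu(b|b')}.$$
Since $(b_n(\xi)|b_n(\xi'))\le(\xi|\xi')+2D$, we obtain $I(\mu_n)\le C_0^2e^{4\nu D}I(\mu)$. The measure $\mu_n$ is a countable positive combination of translates of $\mu_+$, so $R^*(f\mu_n)\in\mathcal H_0$.

As $\mu_+$ has no atoms, $b_*\mu_+\to\delta_\xi$ whenever $bo\to\xi$. Thus $\mu_n\to\mu$ with bounded energies, and $R^*(f\mu)\in\mathcal H_0$. ∎

**Corollary 3.7.** *If $\Gamma$ is recurrent, then $\pi|_\Gamma$ is irreducible.*

*Proof.* The group is Zariski dense and $2\nu<2\rho=\delta$. The area measure $d\xi$ is concentrated on $\Lambda_c$, and it has finite energy because $\nu<\rho$. The vectors $R^*(f\,d\xi)$ span a nonzero $G$-invariant subspace, so $\mathcal H(\Lambda_c)=\mathcal H$. ∎

**Corollary 3.8.** *Let $\Gamma$ be an infinite normal subgroup of a lattice $\Gamma_0$. If $2\nu<\delta$, then $\pi|_\Gamma$ is irreducible. Otherwise it is contained in a multiple of the regular representation.*

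*Proof.* By the Borel density theorem, $\Gamma$ is Zariski dense. Its conical limit set is $\Gamma_0$-invariant, hence so is $\mathcal H(\Lambda_c)$. If $2\nu<\delta$, this space is nonzero, and Corollary 3.7 for $\Gamma_0$ shows that it is $\mathcal H$.

If $2\nu>\delta$, apply Theorem 3.6(2). For $2\nu=\delta$ we use the following theorem [R2, MYJ]: a non-elementary normal subgroup of a discrete group, whose Poincaré series diverges at its critical exponent, has the same critical exponent as the larger group. Here $\delta=2\nu<2\rho$, so the series converges and Theorem 3.6(2) applies again. ∎

**Remark 3.9.** Let $H$ be one of the subgroups in [Z] and let $\Gamma$ be a cocompact lattice in $H$. Then $\Lambda_c$ is the subsphere $S^\flat$, and $\mathcal H(S^\flat)$ is the component constructed there.

### 3.5. Rigidity

Two representations of $\Gamma$ are *quasi-equivalent* if there is an isomorphism of the generated von Neumann algebras that matches the images of each $\gamma$. Unitary equivalence implies quasi-equivalence.

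**Theorem 3.10.** *For $j=1,2$, let $G_j$ be as in §2.1. Let $\iota_j:\Gamma\to G_j$ be injective, with discrete Zariski dense image of critical exponent $\delta_j$. Let $\pi_j$ be the composition of $\iota_j$ with a spherical complementary series of parameter $\nu_j$.*

1. *If $2\nu_1<\delta_1$, then $\pi_1$ and $\pi_2$ are quasi-equivalent if and only if $\nu_1=\nu_2$ and $\iota_2=\theta\circ\iota_1$ for a Lie group isomorphism $\theta:G_1\to G_2$.*
2. *If $2\nu_j>\delta_j$ for both $j$, they are always quasi-equivalent.*

*Proof.* By Zariski density, every nontrivial conjugacy class of $\Gamma$ is infinite. So the regular representation is factorial, and (2) follows from Theorem 3.6(2). In (1) only necessity needs proof.

Put $\psi_j(\gamma)=\nu_j|\iota_j\gamma|$ and let $e_j$ be the spherical vectors. Construct $\Sigma$ and $\omega_n$ for $\iota_1$. By Lemma 3.1, (2.3) and Lemma 3.3(2), the operators $\pi_1(\omega_n)$ are uniformly bounded and converge weakly to an operator $\Theta_1$ of rank one. Thus
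$$\Theta_1\pi_1(h)\Theta_1=c(h)\Theta_1\qquad(h\in\Gamma)$$
for scalars $c(h)$. By quasi-equivalence, $\pi_2(\omega_n)$ converges weakly to a nonzero $\Theta_2$ satisfying the same identity. Since $\Theta_2\ne0$, the estimate (2.3) shows that
$$Q_n:=\sum_\gamma\omega_n(\gamma)e^{-\psi_2(\gamma)}\quad\text{satisfies}\quad\liminf Q_n>0.\tag{3.3}$$

The lower bound for the spherical functions now gives $\langle\Theta_je_j,e_j\rangle>0$ for both $j$. Moreover
$$c(h)\langle\Theta_je_j,e_j\rangle=\lim_n\lim_m\sum_{\gamma,\gamma'}\omega_n(\gamma)\omega_m(\gamma')\langle\pi_j(\gamma h\gamma')e_j,e_j\rangle.$$
For $j=1$ the right side is at most $Ce^{-\psi_1(h)}$, by (3.2). For $j=2$ it is at least $C^{-1}e^{-\psi_2(h)}$, by (3.3) and the subadditivity of $\psi_2$. Hence $\psi_1\le\psi_2+C$.

Next, Hölder's inequality and Lemma 3.3(1) give
$$\sum_\Gamma e^{-s\psi_2(\gamma)}\ge Q_n^s\big(\#\Sigma\cdot e^{-s\nu_1L}\big)^n.$$
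The right side tends to infinity for some $s>2$. So $\delta_2>2\nu_2$, and we may exchange the two indices. Thus $\psi_1-\psi_2$ is bounded, and the translation lengths of $\iota_1\gamma$ and $\iota_2\gamma$ are in the fixed ratio $\nu_2:\nu_1$.

We conclude as in [DK]. By Benoist's theorem [Be], the cone generated by the translation vectors of a Zariski dense subgroup has nonempty interior. So $(\iota_1,\iota_2)(\Gamma)$ is not Zariski dense in $G_1\times G_2$. The Lie algebra of its Zariski closure is proper and projects onto both simple factors, so it is the graph of an isomorphism $d\theta$. Since $\Gamma$ normalizes this graph and the centers are trivial, $\iota_2=\theta\circ\iota_1$. Finally $\theta$ preserves translation lengths, so $\nu_1=\nu_2$. ∎

## 4. Restriction of tempered representations

Let $\pi$ now be a unitary principal series. It acts on functions $u:G\to V$, square integrable on $K$, with
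$$u(gp)=\chi(p)^{-1}u(g),\qquad\chi(ma_tn)=e^{(\rho+i\lambda)t}\sigma(m),\quad\lambda\in\mathbb R.$$
Restriction to the limit set here means evaluation almost everywhere.

For smooth vectors we have $|\langle\pi(g)u,v\rangle|\le\|u\|_\infty\|v\|_\infty\Xi(g)$. Here $\Xi$ is Harish-Chandra's spherical function, and $\Xi(g)\le C(1+|g|)e^{-\rho|g|}$. We write $Yu$ for the derived action of $Y\in\mathfrak g$.

### 4.1. Two lemmas

**Lemma 4.1.** *Let $Y\in\mathfrak n$ and let $\mathcal B\subset\mathcal H^\infty$ be compact. There is $C$ such that, for every measurable $u:K\times[1,\infty)\to\mathcal B$ and every $w\in\mathcal H$,*
$$\int_K\int_1^\infty|\langle\pi(ka_{-t})Yu(k,t),w\rangle|^2e^{2\rho t}\,dt\,dk\le C\|w\|^2.$$

*Proof.* We first show that, for $u,v$ in bounded subsets of $\mathcal H^\infty$,
$$|\langle\pi(g)Yu,v\rangle|\le C\,\Xi(g)\,e^{-(g^{-1}|\xi_+)}.\tag{4.1}$$
Write $g=ka_rk'$, and let $\vartheta$ be the angle between $k'\xi_+$ and $\xi_-$. Then $\operatorname{Ad}(k')Y=\bar Y+Z$, with $\bar Y\in\bar{\mathfrak n}$ bounded and $|Z|\le C\vartheta$.

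Move $\bar Y$ past $a_r$ and onto $v$. Since $|\operatorname{Ad}(a_r)\bar Y|\le Ce^{-r}$, we get the bound $C\Xi(g)(e^{-r}+\vartheta)$. The direction of $g^{-1}o$ is $k'^{-1}\xi_-$, so both $e^{-r}$ and $\vartheta$ are $O(e^{-(g^{-1}|\xi_+)})$. This proves (4.1).

Now let $g_i=k_ia_{-t_i}$ and $x_i=g_io$ for $i=1,2$. The ray from $x_i$ to $g_i\xi_+$ passes through $o$. By (4.1), applied to either vector,
$$|\langle\pi(g_1)Yu_1,\pi(g_2)Yu_2\rangle|\le C\,\Xi(g_2^{-1}g_1)\min\big\{e^{-(x_2|o)_{x_1}},\,e^{-(x_1|o)_{x_2}}\big\},$$
where the subscript denotes the base point. The two Gromov products add up to $d(x_1,x_2)$. So the Gram kernel of our family is at most $C\,\Xi(g_2^{-1}g_1)e^{-d(x_1,x_2)/2}$.

Since $\int_G\Xi(g)^2e^{-|g|/2}\,dg<\infty$, Schur's test with the function $\Xi$ shows that this kernel is bounded on $L^2(X)$. For $t\ge1$, the image of $e^{2\rho t}\,dt\,dk$ in $X$ is comparable to the volume. The lemma follows. ∎

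**Lemma 4.2.** *Let $\Gamma$ be recurrent, and let $(\tau,\mathcal E)$ be a finite-dimensional representation of $P$ that is trivial on $N$. A measurable function $F:G\to\mathcal E$ satisfying $F(\gamma gp)=\tau(p)^{-1}F(g)$ is constant almost everywhere.*

*Proof.* By Poincaré recurrence, for almost every $g$ there are $t_j\to\infty$ and $\gamma_j\in\Gamma$ such that
$$g_j:=\gamma_jga_{t_j}\to g,\qquad F(g_j)=\tau(a_{t_j})^{-1}F(g)\to F(g).$$
By the Jordan normal form, $F(g)$ lies in the sum of the eigenspaces of $\tau(A)$ with unitary characters. This subspace is $P$-stable and has a $P$-invariant norm. So we may assume that $\tau$ is isometric. Then
$$|F(g_j\bar n)-F(g_j)|=|F(g\,a_{t_j}\bar na_{-t_j})-F(g)|.$$

By the Lebesgue density theorem on the homogeneous group $\bar N$, for almost every $g$ the right side tends to zero locally in measure. On the other hand, $F$ is a measurable section of a bundle over $S$, and translation of such sections is continuous in measure. So $F(g_j\,\cdot)\to F(g\,\cdot)$ locally in measure on $\bar N$.

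It follows that $F(g\bar n)=F(g)$ for almost all $(g,\bar n)$. Thus the class of $F$ is right invariant under $\bar N$ and $N$, which generate $G$. ∎

### 4.2. The commutant

**Proposition 4.3.** *If $\Gamma$ is recurrent, every bounded operator $T$ commuting with $\pi(\Gamma)$ commutes with $\pi(G)$.*

*Proof.* Choose a Sobolev space $\mathcal H^s$ whose inclusion in $\mathcal H$ is Hilbert–Schmidt, with an orthonormal basis $(v_j)$. Since $\sum\|Tv_j\|^2<\infty$, the series
$$E_gu=\sum_j\langle u,v_j\rangle_s\,(Tv_j)(g)$$
defines a continuous map $E_g:\mathcal H^\infty\to V$ for all $g$ in a conull right $P$-invariant set. For each smooth $u$ we have $E_gu=(Tu)(g)$ almost everywhere. Put $F(g)=E_g\circ\pi(g)$. After discarding a null set,
$$F(\gamma gp)=\chi(p)^{-1}F(g)\,\pi(p).\tag{4.2}$$

We claim that $F(g)$ vanishes on $\mathfrak n\mathcal H^\infty$ for almost every $g$. Fix $Y\in\mathfrak n$ and $u_0\in\mathcal H^\infty$. Let $v$ be a smooth vector whose support in $S$ is a compact subset of $\bar N\xi_+$, and put $z=\int_{\bar N}v(\bar n)\,d\bar n$. Define
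$$J(g,t)=e^{(\rho+i\lambda)t}\big\langle T\pi(g)Y\pi(g)^{-1}u_0,\ \pi(ga_t)v\big\rangle.$$

For any $w\in\mathcal H$, with $d\bar n$ suitably normalized,
$$e^{(\rho+i\lambda)t}\langle w,\pi(ga_t)v\rangle=\int_{\bar N}\langle w(ga_t\bar na_{-t}),v(\bar n)\rangle\,d\bar n.$$
By Lebesgue differentiation this tends to $\langle w(g),z\rangle$ for almost every $g$. The vectors $T(\operatorname{Ad}(g)Y)u_0$ lie in a fixed finite-dimensional space. Hence, for almost every $g$,
$$\lim_{t\to\infty}J(g,t)=\big\langle F(g)Y\pi(g)^{-1}u_0,\ z\big\rangle.\tag{4.3}$$

Let $G_r=\{g:|g|\le r\}$. We show next that
$$\int_{G_r}\int_1^\infty\mathbf 1_{\Gamma G_r}(ga_t)\,|J(g,t)|^2\,dt\,dg<\infty.\tag{4.4}$$
Bound the indicator by a sum over $\Gamma$, and substitute $ga_t=\gamma c$ with $c\in G_r$. Since $T$ commutes with $\pi(\gamma)$, the integrand becomes
$$e^{2\rho t}\,|\langle T\pi(ca_{-t})Yu,\pi(c)v\rangle|^2,\qquad u=\pi(\gamma ca_{-t})^{-1}u_0.$$
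For given $(c,t)$, at most $\#(\Gamma\cap G_{2r})$ elements $\gamma$ satisfy $\gamma ca_{-t}\in G_r$. For each of them $u$ lies in the compact set $\pi(G_r)u_0$. So it suffices to treat one measurable choice $u=u(c,t)$ in this set.

Replace $c$ by $ck$, average over $k\in K$, and put $T_c=\pi(c)^{-1}T\pi(c)$. Expanding $\pi(k)v$ in the basis $(v_j)$ gives
$$|\langle\pi(ka_{-t})Yu,\,T_c^*\pi(k)v\rangle|^2\le C\sum_j|\langle\pi(ka_{-t})Yu,\,T_c^*v_j\rangle|^2.$$
By Lemma 4.1, the integral over $(k,t)$ is at most $C\|T\|^2\sum\|v_j\|^2$, uniformly in $c$. This proves (4.4).

The flow is conservative, so $\int_1^\infty\mathbf 1_{\Gamma G_r}(ga_t)\,dt=\infty$ for almost every $g\in G_r$. By (4.4), the limit (4.3) must be zero. Now let $r\to\infty$, let $z$ and $Y$ run through bases, and let $u_0$ run through a countable dense subset of $\mathcal H^\infty$. The claim follows.

Let $\mathcal E$ be the space of continuous linear maps $\mathcal H^\infty\to V$ vanishing on $\mathfrak n\mathcal H^\infty$. It is finite-dimensional, because the $\mathfrak n$-coinvariants of a Harish-Chandra module are finite-dimensional [W, §3.7]. The action of $P$ on $\mathcal E$ in (4.2) is trivial on $N$. By Lemma 4.2, $F$ equals a constant $F_0$ almost everywhere. Therefore
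$$(Tu)(g)=F_0\big(\pi(g)^{-1}u\big)\qquad(u\in\mathcal H^\infty),$$
and $T$ commutes with $\pi(G)$. ∎

### 4.3. The characterization

**Theorem 4.4.** *For a discrete subgroup $\Gamma\subset G$ the following are equivalent.*

1. *Every irreducible unitary representation of $G$ outside the discrete series is irreducible on $\Gamma$.*
2. *$\sum_\Gamma e^{-2\rho|\gamma|}=\infty$.*
3. *The geodesic flow on $\Gamma\backslash G/M$ is ergodic.*

*Proof.* The equivalence of (2) and (3) was recalled in §2.2.

Assume (2). The trivial representation needs no argument, and the other non-tempered representations are covered by Corollary 3.7. A tempered representation outside the discrete series is a summand of a unitary principal series, so it is covered by Proposition 4.3.

Suppose instead that the series converges. Take a spherical unitary principal series with $\lambda\ne0$. It is irreducible and outside the discrete series, and its spherical function is $O(e^{-\rho|g|})$. So its restriction to $\Gamma$ contains a nonzero subrepresentation of the regular representation. If $\Gamma$ is infinite, this restriction is reducible by §2.2. If $\Gamma$ is finite, it is reducible because it is infinite-dimensional. ∎

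**Remark 4.5.** Theorem 4.4 settles which subgroups satisfy the conclusion of [CS]. For an individual representation and a non-recurrent group, two cases are not decided here. One is $2\nu=\delta$ with divergent Poincaré series, which does not occur for normal subgroups of lattices. The other is that of tempered representations with coefficients of size $|g|e^{-\rho|g|}$, when $\sum_\Gamma|\gamma|^2e^{-2\rho|\gamma|}=\infty$.
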